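\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}

\begin{document}

\title[Breakdown of Lagrangian mean curvature flow]{Colliding heights and the breakdown of
Lagrangian mean curvature flow in Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Lagrangian mean curvature flow cannot in general be continued through its
singularities, as predicted by Joyce. Every compact Calabi--Yau manifold of complex
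dimension at least two contains an open set of closed immersed Lagrangians from which no
unit-regular cyclic Brakke flow remains Lagrangian. Examples can be chosen almost
calibrated and equal to any given special Lagrangian outside a small ball. In dimension
two we also find, in the Hamiltonian isotopy class of every closed embedded special
Lagrangian, an embedded almost calibrated Lagrangian whose flow becomes singular. This
gives a counterexample to the Thomas--Yau conjecture on the flow in a flat four-torus. The
proofs compare the angle-corrected heights of two nearly crossing sheets, and the second
one rests on the height-localised monotonicity formula of Chang, Qiu and Zhang.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
Smoczyk \cite{Sm} proved that a closed Lagrangian in a Calabi--Yau manifold remains
Lagrangian under mean curvature flow for as long as the flow is smooth. This fact underlies
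the programme of Thomas and Yau \cite{TY} for constructing special Lagrangians. Our subject
is what becomes of it once singularities appear.

Let $(X,g,J,\omega,\Omega)$ be a compact Calabi--Yau manifold of complex dimension $n\ge2$.
On an oriented Lagrangian one has $\Omega=e^{i\theta}\mathrm{vol}$, where $\theta$ is the
\emph{Lagrangian angle}, and along the flow
\[
H=J\nabla\theta,\qquad \partial_tF=H,\qquad(\partial_t-\Delta)\theta=0 .
\]
We call a Lagrangian \emph{special} if $\theta=0$, and \emph{almost calibrated} if $\theta$
has oscillation less than $\pi$. Thomas and Yau conjectured that, under a condition on the
phase or on the volume, the flow exists for all time and converges to a special Lagrangian
\cite[Conjecture~7.3]{TY}. For $n=2$, Neves \cite{Ne13} found singularities in every
Hamiltonian isotopy class, but his examples are not almost calibrated. Joyce \cite{Jo}
proposed to continue the flow by surgeries. He also predicted that for some Lagrangians,
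with obstructed Floer cohomology, no continuation is possible \cite[Section~1, (v)]{Jo}.
Brakke flows exist for all time \cite{Il}, so the strongest form of the prediction is that
all of them leave the class of Lagrangians.

To prove this one must exclude every continuation, and continuations are far from unique.
The simplest example is the pair of planes
\begin{equation}\label{eq:planes}
P_\pm=\{y_1=\pm\kappa x_1,\ y_2=\dots=y_n=0\}\subset\C^n,\qquad\kappa=\tan\alpha>0,
\end{equation}
which have the angles $\pm\alpha$ and cross along $Z=\{x_1=0,\ y=0\}$. The pair may remain
static up to an arbitrary \emph{opening time} and then separate into two expanding sheets.
Each of these flows is Lagrangian. The Gaussian density equals $2$ along the crossing and
gives no information on when it opens.

We supply this information by an idea of Chang, Qiu and Zhang \cite{CQZ}: sheets which the
Gaussian density cannot distinguish are distinguished by their angle-corrected heights. The
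\emph{height} is a primitive $\beta$ of the Liouville form, that is, the Reeb coordinate of
the Legendrian lift. A static sheet with angle $\theta$ drifts in height with speed
$-2\theta$, so that $\beta+2t\theta$ is constant on it. The lifts of $P_+$ and $P_-$
therefore meet at exactly one moment, the \emph{collision time} $t_c$.

We construct Lagrangians containing a long near-crossing, along which $t_c$ varies and which
is already open at one end. We show that every Lagrangian continuation opens the crossing at
each point precisely at its collision time. If $t_c$ is negative somewhere, there is thus no
such continuation. If $t_c$ has a strict local minimum, the height-localised kernel of
\cite{CQZ} shows that a smooth flow does not open the crossing there, so the flow cannot be
smooth.

\subsection{Main results}
A \emph{weak flow} is an integral $n$-dimensional Brakke flow $(\mu_t)_{0\le t<t_1}$ with
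the following three properties.
\begin{itemize}
\item It attains its initial measure: $\mu_t\to\mu_0$ as $t\downarrow0$.
\item It is \emph{unit-regular}: every point of Gaussian density one is \emph{regular},
meaning that the flow is smooth with multiplicity one in a space-time neighbourhood of it.
\item It is \emph{cyclic}: for a.e.\ $t$ its flat chain mod $2$ has no boundary.
\end{itemize}
The first two conditions forbid the sudden vanishing of a smooth sheet, and the third
forbids triple junctions. Elliptic regularisation produces such flows for all time
\cite{Il,Wh05,Wh09}. The class also contains every family of closed immersed submanifolds
that flows smoothly except at finitely many surgery times and has continuous area measures.
A weak flow is \emph{Lagrangian} if, for a.e.\ $t$, its tangent planes are Lagrangian
$\mu_t$-a.e. No grading or exactness is required.

\begin{mainthm}[No Lagrangian continuation]\label{thm:A}
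Let $\Sigma\subset X$ be a closed embedded Lagrangian, let $U$ be an open set meeting
$\Sigma$, and let $\delta>0$. There is a Lagrangian immersion $L$ of $\Sigma$, differing
from the inclusion only inside $U$, such that no weak flow on $[0,\delta)$ starting from $L$
is Lagrangian. The same holds for all Lagrangian immersions sufficiently $C^\infty$-close to
$L$. If $\Sigma$ is special, then $|\theta|<\pi/4$ on $L$.
\end{mainthm}

Theorem~\ref{thm:A} follows from Theorem~\ref{thm:criterion}(a). Since every Darboux chart
contains Lagrangian tori, it applies in every $X$. The second result concerns embedded
surfaces.

\begin{mainthm}[Almost calibrated singularities of surfaces]\label{thm:B}
Let $n=2$, and let $\Sigma$, $U$, $\delta$ be as above, with $\Sigma$ special. There is a
Hamiltonian isotopy supported in $U$, along which $|\theta|<\pi/4$, from $\Sigma$ to an
embedded Lagrangian $L$ whose mean curvature flow becomes singular before time $\delta$. So
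does the flow of every Lagrangian sufficiently $C^\infty$-close to $L$. For the real torus
$\Sigma$ in $X=\C^2/(\Z+i\Z)^2$, the surface $L$ is a counterexample to
\cite[Conjecture~7.3]{TY}.
\end{mainthm}

Theorem~\ref{thm:B} follows from Theorem~\ref{thm:criterion}(b). Finally, no universal
bound on the angle prevents either phenomenon. For $n=2$ let $I$ be the complex structure
on $X$ with K\"ahler form $\operatorname{Re}\Omega$. Its smooth complex curves are the
special Lagrangians.

\begin{mainthm}[Small angle]\label{thm:C}
Let $n=2$ and let $(X,I)$ be projective. There is a homology class which contains, for every
$\delta>0$, a connected embedded special Lagrangian $\Sigma$ for which the constructions of
Theorems~\ref{thm:A} and~\ref{thm:B}, with $U=X$, can be carried out with
$|\theta|<\delta$.
\end{mainthm}

\subsection{Relation to the Lagrangian theory}
Our construction follows the picture of \cite[Section~3]{Jo}, in which a small holomorphic
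teardrop collapses. Its guiding example is the translator of Joyce, Lee and Tsui \cite{JLT},
which opens a crossing progressively. The caloric function $\beta+2t\theta$ and the use of
expanders to force a singularity are due to Neves \cite{Ne07,Ne13}. Coordinate functions
vanishing on two planes that meet along a line are exploited in \cite{LSS}.

\emph{Earlier singularities.} Neck pinches with small oscillation of the angle occur in
\cite{Ne07} and \cite{LO}, and singularities with prescribed dynamics in \cite{SS}.
Sz\'ekelyhidi \cite{Sz} treats nondegenerate neck pinches of surfaces, with applications to
questions of Neves and Joyce. A neck pinch is a singularity through which the Lagrangian
flow is expected, and in cases known, to continue. We know of no earlier example as in
Theorem~\ref{thm:A}. The embedded half of Theorem~\ref{thm:C} gives examples of the kind
asked for in \cite[Section~1]{Ne13}. Pinching a thin neck of $\Sigma$ is another natural
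route to such examples, and we claim no priority for their mere existence. In
Theorem~\ref{thm:B}, by contrast, $\Sigma$ is arbitrary.

\emph{What is not proved.} We do not identify the first singularity, and we do not show that
the obstruction in Theorem~\ref{thm:A} arises at the first singular time. We use no Floer
theory, and do not check that the Floer cohomology of those examples is obstructed. The
constant $\pi/4$ is not claimed to be optimal.

\subsection{Relation to the height-localised monotonicity}
In \cite{CQZ} the Gaussian kernel is multiplied by a Gaussian weight in the angle-corrected
height, in order to describe the tangent flows of a Legendrian flow at a given singularity.
Proposition~\ref{prop:mono} below is a version of \cite[Theorem~A]{CQZ} in a Darboux chart,
and its proof is theirs. We include it because our flows have no closed Legendrian lift.
The sequels \cite{CQZb,CQZc} use the same kernel to prove regularity of sheets separated in
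height, and Proposition~\ref{prop:separation} is in that spirit. What is added here is the
use of the collision time, as a function along a crossing, to produce singularities and to
obstruct weak flows.

\subsection{Organisation}
Section~\ref{sec:setting} contains the conventions and the initial data.
Section~\ref{sec:mono} separates sheets of different heights, and Section~\ref{sec:weak}
proves that the opening time equals the collision time. The main theorems are deduced in
Section~\ref{sec:applications}. Appendix~\ref{app} supplies an explicit family of cones.

\section{Conventions, hypotheses and the model}\label{sec:setting}

We first recall the evolution of the height and the standard facts on weak flows. We then
construct the model, a two-valued graph joined to a single plane or to a parabola.

\subsection{Charts and heights}
On $\C^n$ we write $z=x+iy$ and $e_k=\partial_{x_k}$. The flat structure is $g_0$,
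$\omega_0=\sum dx_k\wedge dy_k$, $\Omega_0=dz_1\wedge\dots\wedge dz_n$, and
$\lambda=x\cdot dy-y\cdot dx=\omega_0(z,\cdot)$ is the Liouville form.

Fix a Darboux chart $\Psi$ of $X$ whose differential at $0$ identifies $(g,\Omega)$ with
$(g_0,\Omega_0)$. The \emph{chart of scale $\sigma$} is $z\mapsto\Psi(\sigma z)$, with the
metric $\sigma^{-2}g$, the volume form $\sigma^{-n}\Omega$ and the time $\sigma^{-2}t$. We
denote these again by $g,\Omega,t$. The symplectic form is exactly $\omega_0$, and
$(g,\Omega)\to(g_0,\Omega_0)$ smoothly on compact sets as $\sigma\to0$.

\begin{lemma}\label{lem:height}
Consider a smooth Lagrangian flow $F$ in a chart, with real-valued angle. A primitive
$\beta$ of $F^*\lambda$ at the initial time remains a primitive if it evolves by
$\partial_t\beta=\lambda(H)-2\theta$, and then
\[
\nabla\beta=Jz^\perp,\qquad(\partial_t-\Delta)\beta=-2\theta+O(|\partial g|\,|z|).
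\]
If the flow is a graph $y=y(x,t)$, then a potential $\phi$, with $y=\nabla\phi$, remains a
potential if it evolves by $\partial_t\phi=\theta$. In this case one may take
$\beta=x\cdot y-2\phi$.
\end{lemma}
\begin{proof}
On the flow $\omega_0(H,\cdot)=-d\theta$, so Cartan's formula gives
$\partial_tF^*\lambda=d(\lambda(H)-2\theta)$. The gradient formula follows from
$\lambda=g(Jz,\cdot)$. Next, $\Delta\beta=\operatorname{tr}\overline\nabla\lambda+\lambda(H)$,
the trace being tangential, and the symmetric part of $\overline\nabla\lambda$ is
$-\Gamma^c_{ab}\lambda_c$. For a graph, $(0,\partial_ty)-H$ is tangent, whence
$\partial_ty\cdot dx=d\theta$.
\end{proof}

When the origin is moved to $q$ and lengths are divided by $\eps$, the height becomes
$\eps^{-2}(\beta-\omega_0(q,z))$.

\subsection{Weak flows}
A \emph{blow-up sequence} is a sequence of weak flows on a fixed interval $[0,t_1)$, in
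balls $B_{R_i}$ with $R_i\to\infty$, with $\sup_i\mu^i_0(B_R)<\infty$ for every $R$. The
ambient structures are flat, or come from translated charts whose scales tend to zero. We
use the following standard facts.
\begin{enumerate}
\item[(W1)] \emph{Compactness} \cite{Il,Wh05,Wh09,SW}. A subsequence converges at every
time to a unit-regular cyclic integral Brakke flow in $\C^n$. For a.e.\ $t$ a further
subsequence converges as varifolds, so limits of Lagrangian flows are Lagrangian. In
$\{t>0\}$ the space-time supports converge, and the convergence is smooth near regular
points of the limit.
\item[(W2)] \emph{Barriers} \cite{Br}. If the initial support misses a ball $B_r(q)$ of the
domain, the flow does not reach $q$ before time $r^2/C(n)$. A flow in $\C^n$ stays in every
closed half-space that contains its initial support.
\item[(W3)] \emph{Pseudolocality and uniqueness} \cite{Wh05,INS,CY}. If near $q$ the initial
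data are embedded and converge smoothly with multiplicity one, then the flows converge
smoothly near $(q,0)$. Suppose that this holds at every $q$, and that the limit, possibly
empty, has a smooth properly embedded flow with bounded curvature and tubular neighbourhoods
of uniform size. Then the sequence converges smoothly to that flow on compact sets.
\end{enumerate}

\subsection{The model}\label{subsec:model}
Fix a smooth odd function $G$ with $G'>0$ and $G(\xi)=\xi^2-1$ for $\xi\ge2$. The formulas
\[
\Phi=\pm(x_1^2-x_2^2)\quad\text{for }x_2\ge-\tfrac12|x_1|,\qquad
\Phi=\pm x_2^2\,G(x_1/|x_2|)\quad\text{for }x_2<0
\]
agree on the overlap. They define a smooth two-valued function on $\R^2\setminus\{0\}$,
homogeneous of degree two, whose branches are exchanged around the origin. It vanishes on
three rays, and its gradient vanishes nowhere. For small $m>0$ and $0<\eps\le1$ put
\[
\phi^0_\eps(x)=\tfrac m2\,\Phi(x_1,\eps x_2),\qquad x\in\R^n,\ (x_1,x_2)\ne0 .
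\]
We define $\phi_\eps$ by replacing $\phi^0_\eps$ on $\{x_2>0\}$ with
\begin{equation}\label{eq:phi}
\phi_\eps=\pm\big(\tfrac12\kappa(x)x_1^2-\eps^2b(x)\big).
\end{equation}
There are two choices of $\kappa$ and $b$. Let $\zeta(x)=\zeta_0((x-e_2)/r_0)$, where
$0\le\zeta_0\le1$ is a fixed cut-off, supported in $B_2$ and equal to $1$ on $B_1$.
\begin{enumerate}
\item[(I)] \emph{Immersed case}: $\kappa=m$ and $b=\frac m2x_2^2-m\zeta$.
\item[(E)] \emph{Embedded case}, for $n=2$: $b=\frac m2x_2^2$ and
$\kappa=m+\zeta(\kappa_1-m)$, where
\[
\arctan\kappa_1=\frac{x_2^2\arctan m}{1+(x_2-1)^2}.
\]
\end{enumerate}
In both cases $\phi_\eps=\phi_\eps^0$ outside $B_{2r_0}(e_2)$. Since $\kappa_1(e_2)=m$, we
have $|D^j(\kappa-m)|\le Cmr_0^{1-j}$ for $j\le2$. We fix $r_0<\frac18$, independently of
$m$, so small that $\frac m2\le\kappa\le2m$ and $\kappa+\frac12x_1\partial_1\kappa>0$. Then
\begin{equation}\label{eq:bounds}
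|D^2\phi_\eps|\le Cm,\qquad|\nabla\phi_\eps|\le C(|x_1|+\eps)\qquad\text{on }B_3 .
\end{equation}
In case (E) the graph of $\nabla\phi_\eps$ is embedded. Indeed, on $\{x_2>0\}$ the
derivative $\partial_1\phi_\eps$ vanishes only for $x_1=0$, and there
$\partial_2\phi_\eps=\mp m\eps^2x_2\ne0$. These statements also hold along the linear path
from $\phi_\eps^0$ to $\phi_\eps$.

For $s\ge0$ we define the angle and the \emph{collision time}
\[
\alpha(s)=\arctan\kappa(se_2),\qquad t_c(s)=\frac{b(se_2)}{\alpha(s)} .
\]
Then $t_c\le2$ on $[0,1]$, and
\begin{equation}\label{eq:tc}
\begin{aligned}
&t_c(1)<0&&\text{in case (I)},\\
&t_c(s)=t_c(1)\big(1+(s-1)^2\big)>0\ \text{ for }|s-1|\le r_0&&\text{in case (E)}.
\end{aligned}
\end{equation}

For $n=2$ the functions $w_1=x_1+ix_2$ and $w_2=y_1-iy_2$ are $I$-holomorphic. The parabola
$Q=\{w_1+w_2^2=0\}$ is therefore special Lagrangian. In polar coordinates $(r,\varphi)$ on
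$\R^2$ it is the graph of $\nabla(\frac23r^{3/2}h_*)$, where $h_*(\varphi)=\sin(3\varphi/2)$.

\begin{proposition}\label{prop:model}
There is $C_0$ such that the following holds for all small $m$ and all $0<\eps\le1$. Let
$(N_*,\theta_*)$ be $(\R^n,\pi/4)$ or, if $n=2$, $(Q,C_0m)$. There are $c>0$ and a compactly
supported Hamiltonian isotopy $(\Xi_\nu)_{0\le\nu\le1}$ of $\C^n$ such that
$|\theta|<\theta_*$ on every $\Xi_\nu(cN_*)$, and $N^0_\eps=\Xi_1(cN_*)$ has the following
property.
\begin{enumerate}
\item[\rm(M)] In $B_3$ it is the graph of $\nabla\phi^0_\eps$, except that a piece of this
graph is replaced by a \emph{core} of volume at most $\eps^{n+1}$. The piece and the core
lie within distance $\eps^2$ of $\{0\}\times\R^{n-2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume $n=2$ until the last step.

\emph{Paths of cones.} For a smooth function $h$ on $\R/4\pi\Z$ let $C_h$ be the graph of
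$\nabla(r^2h(\varphi))$. It is a Lagrangian cone with angle $O(\|h\|_{C^2})$. Its link is an
embedded Legendrian circle exactly when $h(\varphi)-h(\varphi+2\pi)$ has only simple zeros.

Both $h_*$ and the angular part of $\frac12\Phi$ satisfy $h(\varphi+2\pi)=-h(\varphi)$ and
have three zeros in $[0,2\pi)$, all simple. They can be joined within this class: move the
zeros by an isotopy commuting with $\varphi\mapsto\varphi+2\pi$ until zeros and signs agree,
and then interpolate linearly. Multiply this path by $m$, and continue it by
$\phi^0_{\eps'}$ with $\eps'$ decreasing from $1$ to $\eps$. This joins $C_{mh_*}$ to the
graph of $\nabla\phi^0_\eps$ through cones with embedded links and $|\theta|\le Cm$. By
Lemma~\ref{lem:cones}, $\R^2$ is joined to $C_{mh_*}$ through cones with embedded links and
$|\theta|<\pi/4$.

\emph{The trace of a path.} We use a standard construction, cf.\ \cite{Ch}. Let
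$\gamma_a\colon S^1\to S^3$, $0\le a\le1$, be the links of a smooth path of such cones. For
a function $a\colon\R\to[0,1]$ put
\[
F(\ell,\cdot)=e^{\ell+i\vartheta}\gamma_{a(\ell)},\qquad
\vartheta=\tfrac12a'(\ell)\,\lambda(\partial_a\gamma_a).
\]
Then $F^*\lambda=e^{2\ell}(d\vartheta+2\vartheta\,d\ell)=d(e^{2\ell}\vartheta)$, so
$F^*\omega_0=0$. If $|a'|+|a''|$ is small, then $e^{-\ell}dF$ is close to the corresponding
differential for the cone, and $F(\ell,\cdot)$ is an embedding into the sphere of radius
$e^\ell$. Thus $F$ is a Lagrangian embedding whose angle is as close as we wish to that of
the cones.

Let $a$ rise slowly from $0$ to $1$, remain equal to $1$ on a long interval, and return
slowly to $0$. The functions $\nu a$, $0\le\nu\le1$, give an isotopy of the initial cone,
supported in an annulus. For $N_*=\R^2$ we use the whole path, from $\R^2$ to the graph of
$\nabla\phi_\eps^0$. The disc enclosed by the annulus $\{a=1\}$ does not depend on the
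length of that interval. Taking the interval long and dilating, we obtain (M).

\emph{The parabola.} Write $\ell=\log r$, so that $Q$ has the potential $r^2A_0(\ell)h_*$
with $A_0=\frac23e^{-\ell/2}$. Choose $A>0$ with $-1\le(\log A)'\le0$ and
$|(\log A)''|\le1$, such that $A=A_0$ where $A_0\ge2m$ and for large $\ell$, and $A=m$ on an
interval. This interval can be prolonged to the right at will without changing $A$ on its
left. In the polar frame,
\[
\nabla(r^2Ah_*)=r\big((2A+A')h_*,\ Ah_*'\big)\ne0,
\]
and the Hessian is $O(m)$ where $A\neq A_0$. The same holds when $\log A_0$ and $\log A$ are
interpolated linearly. Hence $Q$ is isotopic, with $|\theta|\le Cm$, to a surface containing
a long annulus of $C_{mh_*}$. We apply the previous step in this annulus, to the part of the
path that starts at $C_{mh_*}$.

In both cases we have a compactly supported isotopy of properly embedded Lagrangian copies
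of $\R^2$. Its variation is a closed $1$-form with compact support, and so has a primitive
$H_\nu$ with compact support. Extending $H_\nu$ to $\C^2$ gives $\Xi_\nu$.

\emph{Higher dimensions.} Let $F_\nu=\Xi_\nu|_{\R^2}$, with
$\omega_0(\partial_\nu F_\nu,dF_\nu)=dH_\nu$. Choose a compactly supported
$\nu\colon\R^{n-2}\to[0,1]$ that equals $1$ on $B_3$ and has small first and second
derivatives. The Lagrangian suspension
\[
(p,\xi)\longmapsto\big(F_{\nu(\xi)}(p),\ \xi-iH_{\nu(\xi)}(p)\nabla\nu(\xi)\big)
\]
is an embedding, and pulls $\omega_0$ back to $d\nu\wedge dH_\nu+dH_\nu\wedge d\nu=0$. Its
angle is close to that of $F_{\nu(\xi)}$, and in $B_3$ it is $F_1(\R^2)\times\R^{n-2}$. So
(M) holds if the two-dimensional core is small enough. Multiplying $\nu$ by constants in
$[0,1]$ gives the isotopy, which is Hamiltonian as before.
\end{proof}

From now on $m$ and $N_*$ are fixed. The \emph{model} $N_\eps$ is obtained from $N^0_\eps$
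by replacing $\phi^0_\eps$ with $\phi_\eps$. By \eqref{eq:bounds}, after increasing $C_0$
and decreasing $m$, the bound $|\theta|<\theta_*$ persists during this replacement.

\section{Height-localised separation of sheets}\label{sec:mono}

This section concerns smooth flows that carry a real angle and a height as in
Lemma~\ref{lem:height}. The weighted kernel shows that the Legendrian lift of such a flow
stays near its initial position for a definite time. Two crossing sheets of different
heights can then be treated as separate flows.

\subsection{The weighted kernel}
For a centre $(q,\bar t)$ and a height $\beta_0$ put $\tau=\bar t-t$,
$f=\frac14g_q(z-q,z-q)$ and
\[
\rho=(4\pi\tau)^{-n/2}e^{-f/\tau},\qquad
v=\frac{\beta-\omega_0(q,z)-\beta_0-2\tau\theta}{\tau},\qquad\chi(v)=e^{-v^2/64}.
\]

\begin{proposition}[{cf.\ \cite[Theorem~A]{CQZ}}]\label{prop:mono}
Let the flow be proper in $B_\eta(q)$ for $\bar t-\tau_0\le t\le\bar t$, where
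$0<\tau_0\le\eta^2$. Assume that $|g-g_0|+\eta|\partial g|\le\frac12$ on this ball, and that
$\mu_t(B_r(q))\le Dr^n$ for $r\le\eta$. If $(F,\beta)=(q,\beta_0)$ at a point $(p,\bar t)$,
then
\[
1\le\int_{B_\eta(q)}\chi(v)\rho\,d\mu_{\bar t-\tau_0}+C(n)D\,\frac{\sqrt{\tau_0}}\eta .
\]
\end{proposition}
\begin{proof}
We may take $\eta=1$ and $q=0$. With $r=|z|$ we have
\[
\overline\nabla f=\tfrac12z+O(r^2),\qquad\overline\nabla^2f=\tfrac12g+O(r),\qquad
|\overline\nabla f|^2=f+O(r^3).
\]
Put $S=H+(\overline\nabla f)^\perp/\tau$. Huisken's computation \cite{Hu} and
Lemma~\ref{lem:height} give
\begin{gather*}
(\partial_t+\Delta-|H|^2)\rho=\big(-|S|^2+O(r/\tau+r^3/\tau^2)\big)\rho,\\
(\partial_t-\Delta)v=v/\tau+O(r/\tau),\qquad\nabla v=J(z^\perp/\tau+2H).
\end{gather*}
In particular $|\nabla v|^2\le8|S|^2+Cr^4/\tau^2$. The weight satisfies $v\chi'\le0$,
$-\chi''\le\chi/32$ and $|\chi'|+\chi'^2/\chi\le C$.

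Let $\psi$ be the square of a cut-off supported in $B_1$ and equal to $1$ near $0$. Then
$(\partial_t-\Delta)\psi=-\operatorname{tr}\overline\nabla^2\psi$ is bounded, and
$2|\chi'||\nabla\psi||\nabla v|\le\frac1{32}\psi\chi|\nabla v|^2+C$. Hence
\[
(\partial_t-\Delta)(\psi\chi)\le\tfrac1{16}\psi\chi|\nabla v|^2+C(1+r/\tau),
\]
and therefore
\[
\frac d{dt}\int\psi\chi\rho\,d\mu_t\le-\frac12\int\psi\chi|S|^2\rho\,d\mu_t
+C\int_{B_1}\Big(1+\frac r\tau+\frac{r^3}{\tau^2}\Big)\rho\,d\mu_t\le CD\tau^{-1/2}.
\]

It remains to see that $\liminf_{\tau\to0}\int\psi\chi\rho\,d\mu_t\ge1$. The function
$u=\tau v$ and its time derivative vanish at $(p,\bar t)$, so $u(p,t)=O(\tau^2)$. At
intrinsic distance $d$ from $p$, smoothness gives
$|\nabla u|=|z^\perp+2\tau H|=O(\tau+d^2)$. Thus $v\to0$ uniformly on
$\{d\le R\sqrt\tau\}$ for each $R$, and the sheet through $p$ contributes $1$ in the limit.
\end{proof}

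\subsection{Two crossing planes}
Let $P_\pm$ and $\alpha$ be as in \eqref{eq:planes}. Convergence to $P_+\sqcup P_-$ means
that, in each fixed ball, the immersions eventually consist of two sheets, which converge
smoothly to $P_+$ and to $P_-$.

\begin{proposition}\label{prop:separation}
Consider a blow-up sequence of smooth flows on $[t_0,t_1)$, and let $t_c\notin[t_0,t_1]$.
Suppose that at time $t=t_0$ the immersions converge to $P_+\sqcup P_-$, with
\[
\theta_i\to\pm\alpha,\qquad\beta_i\to\pm2\alpha(t_c-t)\qquad\text{on }P_\pm .
\]
Then the same holds smoothly on compact subsets of $\C^n\times[t_0,t_1)$.
\end{proposition}
\begin{proof}
Let $d=\min_{[t_0,t_1]}2\alpha|t_c-t|>0$. By iteration it suffices to prove the assertion
for $t-t_0<\tau_0$, with $\tau_0$ depending only on $n$, $\alpha$ and $d$. Put
$\beta_\pm=\pm2\alpha(t_c-t_0)$, and consider the open neighbourhoods of the lifted planes
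\[
U_\pm=\big\{(q,\beta_0):\ |z-q|<2\eta\ \text{ and }\
|\beta_\pm-\omega_0(q,z)-\beta_0|<\eta^2\ \text{ for some }z\in P_\pm\big\}.
\]

These sets are disjoint for a small $\eta=\eta(\alpha,d)$. Indeed, for $z_\pm\in P_\pm$ with
$x_1$-coordinates $\xi_\pm$ we have
$|\omega_0(z_+,z_-)|=2\kappa|\xi_+\xi_-|\le C(\alpha)|z_+-z_-|^2$, and
\[
\omega_0(q,z_+-z_-)=\omega_0(q-z_+,z_+-z_-)-\omega_0(z_+,z_-).
\]
A common point would therefore give $2d\le|\beta_+-\beta_-|\le C(\alpha)\eta^2$.

Fix $R$. By the local form of Huisken's monotonicity formula, for large $i$ the area ratios
at centres in $B_R$ and radii at most $\eta$ are bounded by some $D=D(n)$. Suppose that, at a
time $\bar t<t_0+\tau_0$, the $i$-th flow has a point with position $q\in B_R$ and height
$\beta_0$, and that $(q,\beta_0)\notin U_+\cup U_-$. For large $i$ we then have
$\bar t>t_0$, and $|\beta_i-\omega_0(q,z)-\beta_0|\ge\eta^2/2$ on the part of the initial
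immersion in $B_\eta(q)$. There $|v|\ge\eta^2/(2\tau_0)-4$. For small $\tau_0/\eta^2$,
Proposition~\ref{prop:mono} gives the contradiction
\[
1\le CD\Big(\chi\Big(\frac{\eta^2}{2\tau_0}-4\Big)+\frac{\sqrt{\tau_0}}\eta\Big)<1 .
\]

Hence, for $t<t_0+\tau_0$, the preimages of $U_+$ and $U_-$ divide the flow in $B_R$ into
two proper flows, each starting from one sheet. Let $R\to\infty$ slowly with $i$ and apply
(W3) to each of them. They converge smoothly to the static planes. The limits of the heights
follow from $\partial_t\beta=\lambda(H)-2\theta$.
\end{proof}

\section{Weak limits along the crossing}\label{sec:weak}

No smoothness is assumed in this section. We classify the Lagrangian weak flows that start
from two crossing planes. We then use the heights, which survive on the regular part of a
weak flow, to determine which of them occur along the model.

\subsection{Flows out of a crossing}
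The lines $y_1=\pm\kappa x_1$ divide $\C$ into four sectors. The boundary of each sector is
a Lipschitz graph, which flows self-similarly into a smooth convex curve inside the sector,
asymptotic to its sides \cite{EH}. At time $1$, let $\Gamma^h$ be the pair of these curves
that are graphs over the $x_1$-axis, and $\Gamma^v$ the pair that are graphs over the
$y_1$-axis.

\begin{lemma}\label{lem:cross}
Let $\cM$ be a Lagrangian weak flow in $\C^n$ on $[0,6)$ starting from $P_+\cup P_-$. There
are $t_o\in[0,5]$ and $\Gamma\in\{\Gamma^h,\Gamma^v\}$ such that $\cM$ is static for
$t<t_o$, and equals $\sqrt{t-t_o}\,\Gamma\times\R^{n-1}$, with multiplicity one, for
$t_o<t\le5$.
\end{lemma}
\begin{proof}
\emph{Splitting.} By (W2) the flow lies in $\{y_2=\dots=y_n=0\}$. A Lagrangian plane in this
subspace contains $e_2,\dots,e_n$. The mean curvature of an integral varifold is normal
\cite{Br}, so for a.e.\ $t$, for $k\ge2$ and for every test function $\psi$,
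\[
\int\partial_{x_k}\psi\,d\mu_t=-\int\psi\,\langle H,e_k\rangle\,d\mu_t=0 .
\]
Thus the support and the Gaussian densities are invariant under translations along $Z$.
Write $\Gamma_t\times\R^{n-1}$ for the time slices of the support.

\emph{The opening time.} By the monotonicity formula, the density at $(q,t)$ is at most
$\sum_\pm e^{-\operatorname{dist}(q,P_\pm)^2/4t}\le2$. If it equals $2$, then $q\in Z$ and
the flow is self-similar about $(q,t)$ at earlier times, hence static. Let $t_o$ be the
supremum of such times $t\le5$, and $t_o=0$ if there are none. For $t_o<t\le5$ all densities
are less than $2$.

The flow tends to $P_+\cup P_-$ as $t\downarrow t_o$; if $t_o>0$ this follows from
unit-regularity away from $Z$. Apply (W3) to its rescalings by $(t-t_o)^{-1/2}$ about points
far from $Z$. We find $C$ such that, outside $B_{C\sqrt{t-t_o}}$, the set $\Gamma_t$
consists of four smooth graphs over the four rays. They approach the rays at infinity,
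uniformly in $t\le5$.

\emph{Regularity.} A tangent flow at a time in $(t_o,5]$ is the product of $\R^{n-1}$ with a
cyclic shrinking $1$-varifold of entropy less than $2$. Each tangent cone of this varifold
has fewer than four rays, counted with multiplicity, and their number is even \cite{Wh09}.
By Allard's theorem \cite{Si} the varifold is a smooth embedded shrinking curve, hence a line
or a circle \cite{AL}. A line gives a regular point. In the case of a circle, a space-time
neighbourhood of the point contains only one small closed curve, which vanishes at that
point. In particular, a singular point is never a limit of points of the flow at later
times.

It follows that a smooth closed component of $\Gamma_t$ can be continued backwards, as a
smooth closed embedded curve, down to time $t_o$. The area it encloses increases as time
decreases. But it lies in $B_{C\sqrt{t-t_o}}$, which is a contradiction. So there are no
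closed components, and therefore no singular points.

\emph{Identification.} Now $\Gamma_t$ consists of two disjoint properly embedded arcs, so
each arc joins two adjacent rays. It lies within $C\sqrt{t-t_o}$ of the boundary of the
corresponding sector and is asymptotic to it. The translates of the expander along the axis
of the sector are then barriers on both sides. Letting the translations tend to zero
identifies the arc with the expander.
\end{proof}

\subsection{The opening time is the collision time}
We consider the following situation, in either of the cases (I) and (E).
\begin{enumerate}
\item[(H)] We have $\eps_i\to0$, and $\cM^i$ is a Lagrangian weak flow in $X$ starting from
a closed immersed Lagrangian $L_i$. In a chart of scale $\sigma_i\to0$ it is defined for
$0\le t<6\eps_i^2$. On $B_3$ in this chart, $(g,\Omega,L_i)$ is $\eps_i^3$-close in $C^i$ to
$(g_0,\Omega_0,N_{\eps_i})$.
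\end{enumerate}
Given $s_i\to s\in[-1,\frac32]$, we \emph{rescale at $s_i$} by moving the origin to
$s_ie_2$ and dividing lengths by $\eps_i$ and times by $\eps_i^2$. By (M) and
\eqref{eq:bounds} this gives a blow-up sequence, in which the volume of the core tends to
zero. The potential $\phi^0_{\eps_i}$ becomes $\frac m2\Phi(x_1,s_i+\eps_ix_2)$. There are
two kinds of limits.

\emph{If $s<0$}, the initial data converge smoothly to the two disjoint graphs
$y_1=\pm k(x_1,0)$, times $\R^{n-1}$, where $k(x_1,0)=\frac m2|s|G'(x_1/|s|)>0$. By (W3) and
\cite{EH} the limit flow is given by $y_1=\pm k(x_1,t)$, where $k>0$ is smooth and solves
\begin{equation}\label{eq:csf}
\partial_tk=\partial_1(\arctan\partial_1k).
\end{equation}

\emph{If $s\ge0$}, the rescaled potentials tend to
\begin{equation}\label{eq:limit}
\pm\big(\tfrac12\kappa x_1^2-\alpha t_c\big),\qquad
\kappa=\kappa(se_2),\quad\alpha=\alpha(s),\quad t_c=t_c(s).
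\end{equation}
The initial data converge to $P_+\cup P_-$ as measures, and smoothly away from $Z$. By (W3)
and the area ratio bounds the limit attains its initial measure, so it is one of the flows
of Lemma~\ref{lem:cross}. For $s>0$ the initial data converge to $P_+\sqcup P_-$, with
heights $\pm2\alpha t_c$.

\begin{theorem}\label{thm:opening}
Assume (H), and let $s_i\in[-1,1]$ tend to $s\ge0$. Every limit of the rescalings at $s_i$
has $\Gamma=\Gamma^h$ and $t_o=t_c(s)$. In particular $t_c\ge0$ on $[0,1]$.
\end{theorem}
\begin{proof}
We transport the height in time on the two sides of the crossing, and compare the result
with its transport in space across the opened crossing. As $\beta=x\cdot y-2\phi$, we may
work with potentials. Limits are taken along subsequences.

By (W2) and \eqref{eq:bounds}, the support of $\cM^i$ in $B_2$ satisfies
$|y|\le C(|x_1|+\eps_i)$. Hence no part of it over $\{|x_1|\le C\eps_i\}$ escapes in the
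$y$-direction under rescaling. We call its part in $B_2\cap\{y_1>0\}$ the \emph{upper half}.
The segments below lie in the $(x_1,x_2)$-plane.

\emph{The two sides.} Choose $K\ge3$ such that the vertices of $\sqrt5\,\Gamma^v$ lie in
$\{|x_1|<K-1\}$ for all $\kappa\in[\frac m2,2m]$. Near $x_1=\pm K$, every limit flow
consists for $0\le t\le5$ of one smooth graph with $y_1>0$ and one with $y_1<0$. By (W1) and
(W3), for large $i$ the upper half is therefore a smooth graph, for $0\le t\le4\eps_i^2$,
over a neighbourhood of each of the segments $\{x_1=\pm K\eps_i,\ |x_2|\le1\}$.

Let $\phi_i^\pm$ be potentials of these two graphs. At time $0$ we choose them
$O(\eps_i^3)$-close on the segments to the branch of $\phi_{\eps_i}$ with
$\partial_1\phi_{\eps_i}>0$. We let them evolve by $\partial_t\phi^\pm_i=\theta$, as in
Lemma~\ref{lem:height}.

\emph{The mismatch.} Let $\mathcal G_i$ be the set of $s\in[-1,1]$ such that, at time
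$4\eps_i^2$, the upper half is a smooth graph of regular points over a neighbourhood of
$\{|x_1|\le K\eps_i,\ x_2=s\}$. This set is relatively open. For $s\in\mathcal G_i$ put, at
that time,
\[
\Pi_i(s)=\eps_i^{-2}\Big(\int_{-K\eps_i}^{K\eps_i}y_1(x_1,s)\,dx_1
-\phi_i^+(K\eps_i,s)+\phi_i^-(-K\eps_i,s)\Big).
\]
At regular points the flow is Lagrangian at every time, by continuity, so
$\partial_2y_1=\partial_1y_2$. Since $\partial_2\phi_i^\pm=y_2$, we get $\Pi_i'=0$. Thus
$\Pi_i$ is constant on each component of $\mathcal G_i$.

\emph{Its limit.} Let $s_i\in\mathcal G_i$ tend to $s$, and take a limit of the rescalings
at $s_i$. Its support at time $4$ meets $\{x_1=0\}$, which excludes $\Gamma=\Gamma^v$ with
$t_o<4$. So for $t\le4$ the limit has the form $y_1=\pm k(x_1,t)$ with $k\ge0$ continuous.
By the convergence of the supports, the rescaled integrands in $\Pi_i(s_i)$ tend uniformly
to $k(\cdot,4)$. At $x_1=\pm K$ the convergence is smooth for $0\le t\le4$. Hence
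$\Pi_i(s_i)\to\Pi(4)$, where
\[
\Pi(t)=\int_{-K}^Kk(x_1,t)\,dx_1-\phi^+(t)+\phi^-(t),\qquad
\frac{d\phi^\pm}{dt}=\arctan\partial_1k(\pm K,t).
\]
While $k$ is smooth, $\Pi'=0$ by \eqref{eq:csf}. While the crossing is static,
$k=\kappa|x_1|$ and $\Pi'=-2\alpha$.

If $s<0$, then $\phi^\pm(0)$ are the values at $\pm K$ of the primitive
$\frac m2s^2G(x_1/|s|)$ of $k(\cdot,0)$, so $\Pi(0)=0$. If $s\ge0$, then \eqref{eq:limit}
gives $\phi^\pm(0)=\pm(\frac12\kappa K^2-\alpha t_c)$, so $\Pi(0)=2\alpha t_c$. Therefore
\begin{equation}\label{eq:mismatch}
\lim_i\Pi_i(s_i)=
\begin{cases}
0,&s<0,\\
2\alpha(s)\big(t_c(s)-\min\{t_o,4\}\big),&s\ge0 .
\end{cases}
\end{equation}

\emph{Propagation.} The rescalings at $-1$ converge smoothly, so $-1\in\mathcal G_i$ for
large $i$, and $\Pi_i(-1)\to0$. Let $\mathcal I_i$ be the component of $\mathcal G_i$
containing $-1$, and let $s_i\in\mathcal I_i$ tend to $s$. Then $\Pi_i(s_i)=\Pi_i(-1)\to0$.
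If $s\ge0$, then \eqref{eq:mismatch} and $t_c\le2$ force $t_o=t_c(s)$, and hence
$\Gamma=\Gamma^h$. This is the assertion for sequences in $\mathcal I_i$.

For either sign of $s$, the limit consists near time $4$ of two disjoint smooth graphs. By
(W1), $\mathcal G_i$ then contains $[s_i-\eps_i,s_i+\eps_i]\cap[-1,1]$ for large $i$.
Applying this to points $s_i\in\mathcal I_i$ within $\eps_i/2$ of $\sup\mathcal I_i$, we
conclude that $\mathcal I_i=[-1,1]$ for all large $i$.
\end{proof}

\section{Applications}\label{sec:applications}

We combine Sections~\ref{sec:mono} and~\ref{sec:weak} into a local criterion. The main
theorems then follow by inserting the model into $X$ at a small scale.

\subsection{A criterion for breakdown}

\begin{theorem}\label{thm:criterion}
For all sufficiently small $\eps$ the following holds. Let $L^j$ be closed immersed
Lagrangians in $X$ which, in charts of scales $\sigma_j\to0$, converge to $N_\eps$ smoothly
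on compact sets. Then for large $j$:
\begin{enumerate}[\rm(a)]
\item in case {\rm(I)}, no Lagrangian weak flow on $[0,6\eps^2\sigma_j^2)$ starts from $L^j$;
\item in case {\rm(E)}, no smooth flow on $[0,6\eps^2\sigma_j^2)$ starts from $L^j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Otherwise there are $\eps_i\to0$ such that, for each $i$, such flows exist for infinitely
many $j$. A smooth Lagrangian flow is a Lagrangian weak flow, so choosing $j=j(i)$ large we
obtain (H). In case (I), Theorem~\ref{thm:opening} contradicts $t_c(1)<0$. This proves (a).

For (b) we show that the rescalings at $s=1$ converge to the static pair $P_+\cup P_-$ on
$[0,5)$. This contradicts Theorem~\ref{thm:opening}, because $t_c(1)\le2$.

\emph{The height is defined.} Outside a compact set, $N_{\eps_i}$ is a plane or a parabola.
So there is a disc in $N_{\eps_i}$, containing $N_{\eps_i}\cap B_4$, such that $N_{\eps_i}$
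is $\eps_i$-close in $C^i$ to a single flat disc in the unit ball about each boundary point.
Let this disc lie in $B_{\Lambda_i}$. We take $j(i)$ so large that the closeness in (H)
holds on $B_{2\Lambda_i}$, and we let $D_i\subset L_i$ be the corresponding disc.

Apply (W3) at scale $\eps_i$ about points of $\partial D_i$. These points move by
$o(\eps_i)$ up to time $5\eps_i^2$. By the maximum principle for $|z|^2$, the flow of $D_i$
stays in $B_{2\Lambda_i}$, and the flow of its complement stays outside $B_2$. As $D_i$ is
simply connected, it carries a real angle and a height. We normalise them to agree initially,
up to $O(\eps_i^3)$, with those of the graph of $\nabla\phi_{\eps_i}$ near $e_2$. This is
possible on both sheets at once, because they are joined within the graph by a path of
bounded length around the origin.

\emph{The sheets are separated along a circle.} By \eqref{eq:tc} we can choose
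\[
t_c(1)<t'<t''<t_c(1\pm r_0)<5 .
\]
Let $D_i^\pm\subset D_i$ be the two discs lying initially over
$\overline B_{r_0}(e_2)\subset\R^2$. We claim that their boundary points move by
$o(\eps_i)$ up to time $t''\eps_i^2$.

It suffices to check this along a subsequence of any sequence of boundary points, lying over
$(\xi_i,s_i)$, say. If $|\xi_i|/\eps_i\to\infty$, the other sheet is at distance at least
$c|\xi_i|$. The blow-up at scale $\eps_i$ about the point is then a single plane, and (W3)
applies. If $|\xi_i|/\eps_i$ is bounded, then $s_i\to1\pm r_0$. The collision time there
exceeds $t''$, so Proposition~\ref{prop:separation} applies to the rescalings at $s_i$. In
both cases the rescaled mean curvature tends to zero locally uniformly, which proves the
claim.

\emph{The sheets pass through each other.} Rescale at $s=1$. By the claim, the flows of
$D_i^+$, of $D_i^-$ and of the rest of $D_i$ are three separate blow-up sequences on
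$[0,t'')$. Their initial data tend to $P_+$, to $P_-$ and to the empty set. By (W3) they
converge smoothly to the static flows. Hence at time $t'$ the immersions converge to
$P_+\sqcup P_-$, with heights $\pm2\alpha(t_c(1)-t')$. Since $t_c(1)\notin[t',5]$,
Proposition~\ref{prop:separation} shows that the limit is static on $[t',5)$ as well.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Centre the chart $\Psi$ at a point of $\Sigma\cap U$, with $\R^n$ tangent to $\Sigma$. If
$\Sigma$ is not special, we first multiply $\Omega$ by a unit constant to make this
possible. Take $N_*=\R^n$, with case (I) for Theorem~\ref{thm:A} and case (E) for
Theorem~\ref{thm:B}, and fix $\eps$ as in Theorem~\ref{thm:criterion}.

In the chart of scale $\sigma$, the submanifold $\Sigma$ converges to $\R^n$ as
$\sigma\to0$. Through this chart, $\Xi_\nu$ defines a Hamiltonian isotopy of $X$, supported
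in $U$ for small $\sigma$, and $\Xi_1(\Sigma)$ converges to $N_\eps^0$. Over
$B_{3r_0}(e_2)$ its part in $B_3$ consists of two graphs. Add the corresponding branches of
$\phi_\eps-\phi_\eps^0$ to their potentials, and call the result $L_\sigma$. Then
$L_\sigma\to N_\eps$.

Throughout the deformation, the angles on the modified part converge uniformly to those of
the model. So $|\theta|<\pi/4$ for small $\sigma$ if $\Sigma$ is special. In case (E) the two
graphs remain disjoint during the last step, by Section~\ref{subsec:model}. That step is
then an exact isotopy of embedded Lagrangians, and hence Hamiltonian.

For small $\sigma$ we have $6\eps^2\sigma^2<\delta$, and Theorem~\ref{thm:criterion} gives
the conclusions for $L=L_\sigma$. They also hold in a neighbourhood of $L_\sigma$ for small
$\sigma$. Otherwise we could choose exceptions so close to $L_{\sigma_j}$, for some
$\sigma_j\to0$, that they too converge to $N_\eps$.

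Finally, let $X=\C^2/(\Z+i\Z)^2$ and $\Sigma=\R^2/\Z^2$. We use the formulation of the
Thomas--Yau conjecture in \cite[Section~1]{Ne13}. It asserts long-time existence for an
almost calibrated $L$, provided that
\[
\operatorname{area}(L)\le\Big|\int_{L_1}\Omega\Big|+\Big|\int_{L_2}\Omega\Big|
\]
whenever $L$ is Hamiltonian isotopic to a connected sum of almost calibrated Lagrangians
$L_1$ and $L_2$. Here the two periods are nonzero Gaussian integers, so the right-hand side
is at least $2$. On the other hand $\int_L\cos\theta\,d\mu=1$ and $|\theta|<\pi/4$, so
$\operatorname{area}(L)<\sqrt2$. Thus $L$ satisfies the hypothesis of the conjecture but not
its conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $N_*=Q$, choose $m$ with $C_0m<\delta$, and fix $\eps$ so that
Theorem~\ref{thm:criterion} holds in both cases. Let $c$ be as in
Proposition~\ref{prop:model}. Choose $I$-holomorphic coordinates at $\Psi(0)$ which agree to
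first order with $(w_1,w_2)$, and denote them by the same letters. Fix a very ample line
bundle on $(X,I)$ whose sections generate the $2$-jets at $\Psi(0)$. In a local
trivialisation it has sections
\[
f_0=w_2^2+O(|w|^3),\qquad f_1=w_1+O(|w|^2).
\]
In the chart of scale $\sigma$, the function $\sigma^{-2}(f_0+c\sigma f_1)$ converges to
$w_2^2+cw_1$, which cuts out $cQ$ transversally. By Bertini's theorem, we can perturb
$f_0+c\sigma f_1$ by $o(\sigma^2)$ so that its zero set $\Sigma_\sigma$ is smooth. This
curve is ample, hence connected.

The $\Sigma_\sigma$ are thus embedded special Lagrangians in a homology class independent of
$\delta$, and they converge to $cQ$ in the charts of scale $\sigma$. The preceding proof now
applies with $\Sigma_\sigma$ in place of $\Sigma$, and gives $|\theta|<C_0m<\delta$ for
small $\sigma$.
\end{proof}

\appendix
\section{An almost calibrated path of cones}\label{app}

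The equator of $S^2$ traversed twice is regularly homotopic to the equator traversed four
times \cite{Sma}. We lift an explicit homotopy of this kind to $SU(2)=S^3$.

\begin{lemma}\label{lem:cones}
For small $m$, the plane $\R^2\subset\C^2$ is joined to $C_{mh_*}$ by a smooth path of
Lagrangian cones whose links are embedded circles and on which $|\theta|<\pi/4$.
\end{lemma}
\begin{proof}
The matrices
\[
\qi=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\qj=\begin{pmatrix}0&i\\i&0\end{pmatrix},\qquad
\qk=\begin{pmatrix}-i&0\\0&i\end{pmatrix}
\]
satisfy the quaternion relations. Identify $U\in SU(2)$ with $\gamma=Ue_1\in S^3$. If
$U^{-1}\dot U=c_1\qi+c_2\qj+c_3\qk$, then $\lambda(\dot\gamma)=-c_3$ and
$\Omega_0(\gamma,\dot\gamma)=c_1+ic_2$. So a curve is Legendrian when $c_3=0$, and its cone
then has the angle $\arg(c_1+ic_2)$.

For $a\in[0,\pi]$ and $s\in\R/2\pi\Z$ put
\begin{gather*}
P=3+\cos a,\qquad A=\sin a\,\sin3s,\qquad B=\sin a\,\cos3s,\\
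W=\sqrt{P^2+B^2},\qquad\psi=\arctan(B/P),\\
V=e^{s\qi/2}e^{a\qj/2}e^{3s\qi/2},\qquad\widetilde U=Ve^{-\psi\qj/2},\qquad
U_a(s)=e^{-a\qj/2}\,\widetilde U .
\end{gather*}
Then $U_\pi=e^{s\qi}$ is the link of $\R^2$, and $U_0=e^{2s\qi}$ is its double cover.

\emph{The angle.} We have $V^{-1}\qi V=\cos a\,\qi+A\qj+B\qk$, so that
$2V^{-1}\partial_sV=P\qi+A\qj+B\qk$. Conjugation by $e^{\psi\qj/2}$ takes $P\qi+B\qk$ to
$W\qi$, and $\partial_s\psi=-3AP/W^2$. Hence
\[
2U_a^{-1}\partial_sU_a=W\qi+A\big(1+3P/W^2\big)\qj .
\]
Thus $U_a$ is a Legendrian immersion. Since $W\ge P$ and $\sqrt3\sin a\le P-1$,
\[
|\tan\theta|\le\frac{(P-1)(P+3)}{\sqrt3\,P^2}\le\frac4{3\sqrt3}<1 .
\]

\emph{Embeddedness.} Let $0<a<\pi$. The $\qj$- and $\qk$-components of
$\widetilde U^{-1}\qi\widetilde U$ are $A$ and $3\sin\psi$. So $U_a(s)$ determines $A$ and
$B$, and hence $e^{3is}$. Moreover
$\widetilde U(s+2\pi l/3)=e^{4\pi l\qi/3}\widetilde U(s)$, which equals $\widetilde U(s)$
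only if $3$ divides $l$. Thus $U_a$ is injective.

\emph{The end of the path.} For small $a$ the cone is a graph over the double cover of
$\R^2\setminus\{0\}$, with the potential $\frac12x\cdot y$. So it equals $C_{h_a}$, where
$h_a$ depends smoothly on $a$ and $h_0=0$. At $a=0$,
\[
2U^{-1}\partial_aU=\qj e^{3s\qi}-\qj e^{4s\qi}-(\partial_a\psi)\qj .
\]
Hence $2\partial_ah=\lambda(\partial_a\gamma)=\frac12(\sin3s-\sin4s)$, with $\varphi=2s$.
Therefore $h_a=\frac a4(h_*-\sin2\varphi)+O(a^2)$ in $C^2$.

We follow the path from $a=\pi$ down to a small $a>0$, and then interpolate linearly from
$h_a$ to $\frac a4h_*$. During the interpolation
$h(\varphi)-h(\varphi+2\pi)=\frac a2h_*+O(a^2)$ has only simple zeros, so the links stay
embedded. Finally we change the coefficient $a/4$ to $m$. On these last two pieces the angle
is $O(a+m)$.
\end{proof}

\section*{Use of artificial intelligence}
This paper was written by Claude (Anthropic). It has not been refereed.

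\end{document}
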